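\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand*{\BA}{{\bf A}}
\newcommand*{\BB}{{\bf B}}
\newcommand*{\BK}{{\bf K}}
\newcommand*{\BL}{{\bf L}}
\newcommand*{\BM}{{\bf M}}
\newcommand*{\BN}{{\bf N}}
\newcommand*{\BR}{{\bf R}}
\newcommand*{\BV}{{\bf V}}
\newcommand*{\BW}{{\bf W}}
\newcommand*{\Bm}{{\bf m}}
\newcommand*{\C}{\mathcal{C}}
\newcommand*{\E}{\mathcal{E}}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\HH}{\mathbb{H}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\Hilb}{\mathsf{Hilb}}
\newcommand*{\bra}{\langle}
\newcommand*{\ket}{\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
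\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On dualisable and invertible $C^*$-tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the dualisable $C^*$-categories over a locally compact space $X$, and apply this to $C^*$-tensor categories which are not assumed to be semisimple or rigid. We show that every $2$-dualisable $C^*$-tensor category is Morita equivalent to a direct sum of unitary fusion categories, and that the Morita classes of invertible $C^*$-tensor categories over $X$ form a group isomorphic to $H^4(X, \mathbb{Z})$. We also characterise amenable rigid $C^*$-tensor categories by the existence of an approximate diagonal.
\end{abstract}

\maketitle

\section{Introduction}

The Morita theory of tensor categories is a common language for subfactors, fusion categories and topological field theory, see \cite{Mueger}, \cite{ENO}, \cite{DSPS}. Two classes of objects play a distinguished role in it. Dualisable tensor categories are the local data of extended field theories, according to the cobordism hypothesis \cite{Lurie}. Invertible tensor categories form a Brauer group, one categorical level above the classical one.

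In the algebraic setting a good deal is known about both classes. Fusion categories in characteristic zero are $3$-dualisable \cite{DSPS}. For $2$-dualisability no finiteness is needed: by \cite{BJS} it holds for all tensor categories generated by compact projective objects with duals, including the representation categories of quantum groups used in \cite{BZBJ}. Stefanich \cite{Stefanich} has classified fully dualisable linear categories over a commutative ring in terms of gerbes on finite \'etale covers, and Sanford and Snyder \cite{SS} have identified the group of invertible fusion categories over a field $k$ with $H^3(k, \mathbb{G}_m)$.

A framework for the corresponding questions in operator algebras was set up by Antoun and Voigt \cite{AV}, who study tensor categories, module categories and balanced tensor products in the $2$-category of countably additive $C^*$-categories. See \cite{HNP} for related foundations in the von Neumann algebraic setting. In contrast to earlier work on fields of $C^*$-tensor categories \cite{Vasselli}, \cite{Zito}, neither conjugates nor any form of semisimplicity are part of this framework. The category of Hilbert modules over an arbitrary $C^*$-algebra is an object, and one may hope to find new field theories and new invertible objects among such categories.

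The aim of this paper is to determine what actually occurs. Our basic result, Theorem \ref{dualisable}, concerns a separable $C_0(X)$-algebra $B$. It says that the category of Hilbert $B$-modules is dualisable over $X$ if and only if $B$ has continuous trace and the map from its spectrum to $X$ is a local homeomorphism.

From this we deduce in Theorem \ref{twodualisable} that every $2$-dualisable $C^*$-tensor category is Morita equivalent to a direct sum of unitary fusion categories. Semisimplicity, the existence of conjugates and finiteness are all conclusions here. In particular, the $C^*$-analogue of the result from \cite{BJS} quoted above fails for every rigid $C^*$-tensor category with simple unit and infinitely many simple objects. The relevant condition is the existence of a diagonal, the categorical version of a separability idempotent. Its approximate form leads to an analogue of Johnson's characterisation of amenability \cite{Johnson}: a nuclear $C^*$-tensor category with simple unit has an approximate diagonal if and only if it is the ind-category of an amenable rigid $C^*$-tensor category, see Theorem \ref{diagonals}.

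Invertible objects, on the other hand, exist in abundance. Theorem \ref{brauer} shows that the Morita classes of invertible $C^*$-tensor categories over $X$ form a group isomorphic to $H^4(X, \mathbb{Z})$. This is the counterpart for tensor categories of the Dixmier-Douady classification of continuous trace algebras by $H^3(X, \mathbb{Z})$, see \cite{DD}, \cite{RW}. The cocycles which appear are those of $2$-gerbes \cite{BM}, \cite{Stevenson}. The point is that invertibility alone forces an arbitrary $C^*$-tensor category to have this geometric form. Non-unital $C^*$-categories are essential here, since over a simply connected closed manifold a category with nonzero class has no nonzero finitely presentable objects.

We do not construct a Morita $3$-category, and we make no use of general existence results for bicolimits. Morita equivalence is defined by means of full corners, as in \cite{BGR} and \cite{Mueger}, and $2$-dualisability by the usual explicit conditions. Our statement about $2$-dualisability is a necessary condition, while the statements about dualisable categories, diagonals and invertibility are equivalences.

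The paper is arranged as follows. Section \ref{secprelim} contains background material. In section \ref{secdual} we classify dualisable $C^*$-categories. Section \ref{secdiag} deals with diagonals and $2$-dualisability, and section \ref{secbrauer} with the Brauer group. A standard lemma on open covers is recalled in the appendix.

Throughout, $X$ is a second countable locally compact Hausdorff space. Coefficient $C^*$-algebras are separable and Hilbert modules are countably generated. We write $\Hilb_A$ for the category of Hilbert $A$-modules and $\HH_A$ for the standard module. By a morphism we mean an adjointable operator, that is, a multiplier morphism in the terminology of \cite{AV}. Functors are nondegenerate linear $*$-functors, so they preserve countable direct sums. For objects or functors, $V \leq W$ means that $V$ is unitarily isomorphic to an orthogonal direct summand of $W$. Cohomology is \v{C}ech cohomology.

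\section{Preliminaries} \label{secprelim}

In this section we set up terminology and collect the facts which are used later on.

\subsection{$C^*$-categories over a space}

A $C_0(X)$-algebra is a $C^*$-algebra $A$ with a nondegenerate homomorphism from $C_0(X)$ to the centre of $M(A)$. It comes with a continuous map $p: \hat{A} \to X$, ideals $A_U = C_0(U) A$ for open sets $U \subset X$, and fibres $A_x = A/A_{X \setminus \{x\}}$.

A \emph{$C^*$-category over $X$} is a category $\Hilb_A$ for a $C_0(X)$-algebra $A$. A functor $\Hilb_A \to \Hilb_B$ over $X$ is given by an $A$-$B$-correspondence on which the two actions of $C_0(X)$ agree, and natural transformations are adjointable bimodule maps. If $X$ is a point we drop it from the notation. In this case we obtain, up to equivalence, all singly generated countably additive $C^*$-categories with separable morphism spaces and all functors between them \cite[section 2]{AV}.

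Let $A \otimes_X B$ be the quotient of $A \otimes_{\max} B$ in which the two actions of $C_0(X)$ are identified, and set
$$
\Hilb_A \boxtimes_X \Hilb_B = \Hilb_{A \otimes_X B}.
$$
As in \cite[section 3]{AV} this is a symmetric monoidal structure, with unit $\Hilb_X = \Hilb_{C_0(X)}$. The exterior product of objects is denoted $V \boxtimes W$.

For $\BV = \Hilb_A$ we put $\BV_x = \Hilb_{A_x}$ and $\BV|_U = \Hilb_{A_U}$. Objects, functors and natural transformations have fibres and restrictions, compatibly with $\boxtimes_X$. We also regard $\BV|_U$ as a full subcategory of $\BV$.

We use the following facts, see \cite[chapters 6 and 7]{Lance}. Every $V \in \Hilb_A$ satisfies $V \leq \HH_A$. Consequently $V$ has a frame, that is, a sequence $(h_j)$ with $\sum_j |h_j \ket \bra h_j| = \id$ strictly. If $V$ is full, then the countable multiple $V^\infty$ is isomorphic to $\HH_A$.

\subsection{Tensor categories and Morita equivalence}

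A \emph{$C^*$-tensor category over $X$} is a $C^*$-category $\BA = \Hilb_A$ over $X$ together with a functor $\Bm: \BA \boxtimes_X \BA \to \BA$ over $X$, written $\Bm(V \boxtimes W) = V \otimes W$, a unit object $1$, and unitary associators and unitors satisfying the usual axioms. We mostly suppress associators and unitors in formulas. A tensor equivalence is an equivalence $F$ over $X$ with a unitary natural isomorphism $F(V) \otimes F(W) \to F(V \otimes W)$ compatible with the associators. Such a functor automatically preserves the unit.

The algebra $\End(1)$ is commutative. If $e, f$ are direct summands of $1$, the projections $V \to e \otimes V \otimes f$ are natural in $V$, so they are given by a central projection in $M(A)$. We write $e \BA f$ for the corresponding direct summand of $\BA$. The \emph{corner} $e \BA e$ is a $C^*$-tensor category over $X$ with unit $e$.

\begin{definition}
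The corner $e \BA e$ is full if $1 \leq M \otimes e \otimes N$ for some $M, N \in \BA$. Morita equivalence is the equivalence relation on $C^*$-tensor categories over $X$ generated by tensor equivalence and passage to full corners. We call $\BA$ invertible if $\BA \boxtimes_X \BB$ is Morita equivalent to $\Hilb_X$ for some $\BB$.
\end{definition}

For instance, $\BA$ is a full corner of the infinite matrix category $\KH_\BA$ of \cite[section 5]{AV}. If $e \BA e$ is full in $\BA$ then $e \BA e \boxtimes_X \BB$ is full in $\BA \boxtimes_X \BB$. Hence the Morita classes of invertible categories form an abelian group under $\boxtimes_X$, which we denote by $\Br_2(X)$.

\subsection{Semisimple categories and conjugates}

Let $X$ be a point. We call $\Hilb_A$ \emph{semisimple} if $A$ is a $c_0$-direct sum of algebras of compact operators. Every object is then a countable direct sum of simple objects. In a semisimple $C^*$-tensor category $\BA$ the unit is a sum $1 = \bigoplus_{i \in I} 1_i$ of mutually non-isomorphic simple objects, and every simple object lies in exactly one of the components $\BA_{ij} = 1_i \BA 1_j$. We write $\Irr_i$ for the set of classes of simple objects in $\bigoplus_j \BA_{ij}$.

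We call $\BA$ \emph{rigid} if it is semisimple and every simple object has a conjugate. In this case the theory of \cite{LR} applies. Tensor products of simple objects are finite direct sums. Each simple object $V$ has a dimension $d(V) \geq 1$ and a standard solution $R_V: 1 \to \bar{V} \otimes V$, $\bar{R}_V: 1 \to V \otimes \bar{V}$ of the conjugate equations with $\|R_V\|^2 = \|\bar{R}_V\|^2 = d(V)$. These define the categorical trace $\Tr$. If $V \in \BA_{ij}$ is simple, let $N_{VP}^S$ be the multiplicity of $S \in \Irr_i$ in $V \otimes P$ for $P \in \Irr_j$. Frobenius reciprocity gives
\begin{equation} \label{dimensions}
\sum_S N_{VP}^S \, d(S) = d(V) d(P), \qquad \sum_P N_{VP}^S \, d(P) = d(V) d(S).
\end{equation}
By the Schur test, the matrix $(N_{VP}^S)$ defines an operator $\Gamma_V: \ell^2(\Irr_j) \to \ell^2(\Irr_i)$ with $\|\Gamma_V\| \leq d(V)$.

We say that $\BA$ is of \emph{fusion type} if it is rigid and each $\BA_{ij}$ has only finitely many classes of simple objects.

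If $\BA$ is rigid with simple unit, then $\BA \simeq \ind \C$, where $\C$ is the rigid $C^*$-tensor category of finite sums of simple objects. Recall that $\C$ is \emph{amenable} if there are nonnegative unit vectors $\xi_n \in \ell^2(\Irr)$ such that $\bra \xi_n, \Gamma_V \xi_n \ket \to d(V)$ for all simple $V$, see \cite{HI}.

\section{Dualisable $C^*$-categories} \label{secdual}

In this section we classify the dualisable $C^*$-categories over $X$. As usual, $\BV$ is called \emph{dualisable} if there are a $C^*$-category $\BW$ and functors $\coev: \Hilb_X \to \BV \boxtimes_X \BW$ and $\ev: \BW \boxtimes_X \BV \to \Hilb_X$ over $X$ such that both zigzag compositions are isomorphic to the identity.

\begin{definition}
Let $\BV = \Hilb_B$ and $\BW$ be $C^*$-categories over $X$. We call $\BV$ a retract of $\BW$ if there are functors $F: \BV \to \BW$ and $G: \BW \to \BV$ over $X$ with $\id \leq G \circ F$. We call $\BV$ \'etale if $B$ has continuous trace and $p: \hat{B} \to X$ is a local homeomorphism.
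\end{definition}

Retracts in this sense are a unitary version of the condensations of \cite{GJF}. A retract of a retract is again a retract. Recall also that $B$ has continuous trace iff $\hat{B}$ is Hausdorff and for each $\pi_0 \in \hat{B}$ there is $a \in B$ such that $\pi(a)$ is a projection of rank one for all $\pi$ near $\pi_0$.

\begin{theorem} \label{dualisable}
For a $C^*$-category $\BV = \Hilb_B$ over $X$ the following are equivalent.
\begin{itemize}
\item[a)] $\BV$ is dualisable.
\item[b)] $\BV$ is a retract of $\Hilb_X$.
\item[c)] $\BV$ is \'etale.
\end{itemize}
\end{theorem}

\proof $a) \Rightarrow b)$ Let $\Hilb_C$ be a dual. Then $\coev(1) \leq \HH_{B \otimes_X C} = \HH_B \boxtimes C$, and therefore
$$
\id \cong (\id \boxtimes \ev)(\coev(1) \boxtimes -) \leq \HH_B \boxtimes \ev(C \boxtimes -).
$$
The functor on the right factorises through $\Hilb_X$.

$b) \Rightarrow c)$ A functor $\BV \to \Hilb_X$ is given by a Hilbert $C_0(X)$-module $\E$ with a nondegenerate $C_0(X)$-linear representation $\theta: B \to \LH(\E)$. A functor $\Hilb_X \to \BV$ is given by an object of $\BV$, which is a summand of $\HH_B$. After replacing $\E$ by $\E^\infty$ we therefore have an adjointable isometry
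$$
S: B \to \E \otimes_{C_0(X)} B, \qquad S \circ b = (\theta(b) \otimes 1) \circ S \quad \text{for all } b \in B.
$$
For $a \in M(B)$ the operator $1 \otimes a$ commutes with $\theta(B) \otimes 1$. Hence $\Phi(a) = S^* (1 \otimes a) S$ lies in the centre of $M(B)$, which we identify with $C_b(\hat{B})$.

For $h \in \E$ let $T_h: B \to \E \otimes_{C_0(X)} B$ be the operator $T_h(b) = h \otimes b$. Choose a frame $(h_j)$ of $\E$ and set $s_j = T_{h_j}^* S \in M(B)$. Writing $h_j = \theta(b) k$ we get $s_j = T_k^* S b^*$, so that in fact $s_j \in B$. Moreover
\begin{equation} \label{expansion}
S(b) = \sum_j h_j \otimes s_j b, \qquad \Phi(a) = \sum_j s_j^* a s_j, \qquad \sum_j s_j^* s_j = 1,
\end{equation}
where the first sum converges in norm and the other two strictly.

We show first that $\hat{B}$ is Hausdorff. Let $\pi$ be an irreducible representation on $H_\pi$. The normal unital map $y \mapsto \sum_j \pi(s_j)^* y \pi(s_j)$ on $\LH(H_\pi)$ takes scalar values on $\pi(B)$, hence everywhere. Thus there is a normal state $\phi_\pi$ such that
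\begin{equation} \label{state}
\sum_j \pi(s_j)^* y \, \pi(s_j) = \phi_\pi(y) 1, \qquad \phi_\pi(\pi(a)) = \Phi(a)(\pi).
\end{equation}
For any projection $P$ this gives $\|(1 - P) \pi(s_j)\|^2 \leq \phi_\pi(1 - P)$. By normality the operators $\pi(s_j)$ are compact. They are not all zero, so $\pi(B)$ contains $\KH(H_\pi)$. It follows that $\hat{B}$ agrees with the primitive ideal space, and in particular is a $T_0$-space.

If $J$ is an ideal of $B$ and $\pi \in \hat{J}$, then by normality of $\phi_\pi$ there is a positive $a \in J$ with $\Phi(a)(\pi) > 0$. By (\ref{state}) the continuous function $\Phi(a)$ vanishes outside $\hat{J}$. Hence continuous functions separate the points of $\hat{B}$, and $\hat{B}$ is Hausdorff. As a consequence we have $\pi(B) = \KH(H_\pi)$ for all $\pi$, and the functions $\pi \mapsto \|\pi(b)\|$ are continuous.

Next we show that $B$ has continuous trace. Fix $\pi_0 \in \hat{B}$ and a rank one projection $P$ on $H_{\pi_0}$ with $c = \phi_{\pi_0}(P) > 0$. By functional calculus there is $0 \leq a \leq 1$ in $B$ such that $\pi_0(a) = P$ and $\pi(a)$ is a nonzero projection for all $\pi$ in an open neighbourhood $O$ of $\pi_0$. Define scalars $c_j$ by $\pi_0(a s_j a) = c_j P$. Then $\sum_j |c_j|^2 = c$ by (\ref{state}).

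Let $\epsilon = c/6$ and choose $n$ with $\|\sum_{j > n} a s_j^* s_j a\| < \epsilon$, so that also $\sum_{j > n} |c_j|^2 < \epsilon$. For $\pi \in O$ and a projection $y \leq \pi(a)$ we have
$$
\phi_\pi(y) \pi(a) = \sum_j \pi(a s_j a)^* \, y \, \pi(a s_j a).
$$
The terms with $j > n$ contribute less than $\epsilon$ in norm. By shrinking $O$ we can make $\|\pi(a s_j a - c_j a)\|$ as small as we like for $j \leq n$. We may therefore assume that the remaining terms add up to $\sum_{j \leq n} |c_j|^2 y$ with an error less than $\epsilon$, uniformly in $y$. Then
$$
\|\phi_\pi(y) \pi(a) - c y\| < 3 \epsilon = c/2.
$$
If $0 \neq y \neq \pi(a)$ this yields both $|\phi_\pi(y)| < c/2$ and $|\phi_\pi(y) - c| < c/2$, which is impossible. Hence $\pi(a)$ has rank one for all $\pi \in O$.

Finally we show that $p$ is a local homeomorphism. For $\pi \in O$ let $x = p(\pi)$, and let $v$ be a unit vector in the range of $\pi(a)$. The operator $S$ induces an isometry $S_\pi: H_\pi \to \E_x \otimes H_\pi$ which intertwines $\pi$ and $\theta_x \otimes 1$. Hence $R_\pi = (1 \otimes \bra v|) S_\pi$ intertwines $\pi$ and $\theta_x$. Consider the vector
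$$
\zeta(\pi) = R_\pi v = \sum_j \bra v, \pi(s_j) v \ket \, h_j(x) \in \E_x,
$$
which satisfies $\|\zeta(\pi)\|^2 = \Phi(a)(\pi)$. If $\pi, \sigma \in O$ are distinct points over the same $x$, then $R_\sigma^* R_\pi = 0$, so $\zeta(\pi)$ and $\zeta(\sigma)$ are orthogonal. On the other hand, for $h = \sum_{j \leq n} c_j h_j \in \E$ we have
$$
\|\zeta(\pi) - h(p(\pi))\| \leq \Big\| \sum_{j > n} h_j \otimes a s_j a \Big\| + \sum_{j \leq n} \|h_j\| \, \|\pi(a s_j a - c_j a)\|.
$$
By (\ref{expansion}) the first term tends to zero as $n \to \infty$. After enlarging $n$ and shrinking $O$ we may thus assume that
$$
\|\zeta(\pi) - h(p(\pi))\| < \sqrt{c}/4, \qquad \|\zeta(\pi)\| > \sqrt{c}/2
$$
for all $\pi \in O$. Two such vectors over the same point of $X$ cannot be orthogonal. Hence $p$ is injective on $O$.

To see that $p$ is open, let $J$ be an ideal with $\pi_0 \in \hat{J}$ and choose $b \in J$ with $\pi_0(b) = P$. For $x_0 = p(\pi_0)$ the operator $\theta_{x_0}(b)$ fixes $\zeta(\pi_0) \neq 0$. So there is $k \in \E$ such that the continuous function $\bra k, \theta(b) k \ket$ is nonzero at $x_0$, and therefore $\theta_x(b) \neq 0$ for all $x$ near $x_0$. Since $\theta_x$ factorises through $B_x$, all these points lie in $p(\hat{J})$. As $\pi_0$ was arbitrary, $p$ is open and locally injective.

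$c) \Rightarrow a)$ Let $Y = \hat{B}$ and $C = B^{\mathrm{op}}$. The algebra $B \otimes_Y C$ is Morita equivalent to $C_0(Y)$ over $Y$, see \cite[chapter 6]{RW}. Hence $\Hilb_B$ is invertible, and in particular dualisable, as a $C^*$-category over $Y$, with dual $\Hilb_C$. Let $\ev_Y$ and $\coev_Y$ be the corresponding functors.

The diagonal $\Delta \subset Y \times_X Y$ is open since $p$ is a local homeomorphism, and closed since $Y$ is Hausdorff. Therefore $B \otimes_Y C$ is a direct summand of $B \otimes_X C$. We define $\coev(1)$ to be $\coev_Y(1)$, viewed as a module over $B \otimes_X C$.

Let $\F$ be the completion of $C_c(Y)$ with respect to the $C_0(X)$-valued inner product
$$
\bra f, g \ket(x) = \sum_{p(y) = x} \overline{f(y)} g(y).
$$
It defines a functor $p_*: \Hilb_Y \to \Hilb_X$. We let $\ev$ be restriction to $\Delta$ followed by $p_* \circ \ev_Y$.

For $V \in \BV$ the object $\coev(1) \boxtimes V$ is supported on the subset $\{y_1 = y_2\}$ of $Y \times_X Y \times_X Y$. Its restriction to $\{y_2 = y_3\}$ is the exterior product of $\coev_Y(1)$ and $V$ over $Y$. Applying $\id \boxtimes \ev_Y$ returns $V$, viewed as a module over the summand $B$ of $B \otimes_X C_0(Y)$ corresponding to $\Delta$. On this summand $\id \boxtimes p_*$ is given by the correspondence $\chi_\Delta (B \boxtimes \F)$, which is isomorphic to $B$ via $\chi_\Delta (b \otimes f) \mapsto bf$. All these identifications are natural in $V$. This proves one zigzag identity, and the other follows by symmetry. \qed

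Over a point, the theorem says that the dualisable $C^*$-categories are exactly the semisimple ones. In general, the fibres of an \'etale category $\Hilb_B$ are semisimple, and the simple objects in the fibre at $x$ correspond to the points of $p^{-1}(x)$.

\section{Diagonals and $2$-dualisability} \label{secdiag}

In this section $X$ is a point. We show that a categorical version of separability forces a $C^*$-tensor category to be rigid and finite.

\subsection{Diagonals}

Let $\BA = \Hilb_A$ be a $C^*$-tensor category. We call $\BA$ \emph{nuclear} if $A$ is. We view $\BA \boxtimes \BA$ as an $\BA$-bimodule category via $V \cdot (P \boxtimes Q) \cdot W = (V \otimes P) \boxtimes (Q \otimes W)$. A \emph{central object} is an object $D \in \BA \boxtimes \BA$ with unitaries $c_V: V \cdot D \to D \cdot V$, natural in $V$, such that $c_{V \otimes W} = (c_V \cdot W) \circ (V \cdot c_W)$.

\begin{definition}
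A prediagonal of $\BA$ is a central object $D$ together with an isometry $\eta: 1 \to \Bm(D)$. It is a diagonal if
\begin{equation} \label{diagonal}
\Bm(c_V) \circ (\id_V \otimes \eta) = \eta \otimes \id_V
\end{equation}
for all $V \in \BA$. An approximate diagonal is a sequence of prediagonals such that, for every $V$, the difference of the two sides of (\ref{diagonal}) tends to zero pointwise on $V$.
\end{definition}

The first step follows the pattern of the theorem of Villamayor and Zelinsky that a separable algebra over a field is finite dimensional \cite{VZ}.

\begin{lemma} \label{semisimple}
A nuclear $C^*$-tensor category with a prediagonal is semisimple.
\end{lemma}

\proof Let $F: \BA \to \Hilb$ be the functor given by a faithful representation of $A$ of infinite multiplicity on a separable Hilbert space. Put $T = (\id \boxtimes F)(D) \in \BA$, and let $J \subset A$ be the ideal spanned by $\bra T, T \ket$. Then $T \cong T^\infty \cong \HH_J$.

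The image of $D$ in $\Hilb_{A/J} \boxtimes \BA$ is annihilated by $\id \boxtimes F$. By nuclearity this functor is faithful, so the image is zero. Hence $D$ is a Hilbert module over $J \otimes A$, which gives $D \leq T \boxtimes G$ for the object $G = A$ of $\BA$. In particular $1 \leq \Bm(D) \leq T \otimes G$. Moreover we have
$$
V \otimes T \cong (\id \boxtimes F)(V \cdot D) \cong (\id \boxtimes F)(D \cdot V) \leq T \boxtimes F(G \otimes V),
$$
naturally in $V$. Since $\id \leq - \otimes T \otimes G$, we conclude that $\BA$ is a retract of $\Hilb$. The claim follows from Theorem \ref{dualisable}. \qed

Now let $\BA$ be semisimple. For a prediagonal $(D, \eta)$ and a simple object $V$ define a scalar $\kappa(V)$ by
$$
\kappa(V) \id_V = (\eta^* \otimes \id_V) \circ \Bm(c_V) \circ (\id_V \otimes \eta).
$$
The difference of the two isometries in (\ref{diagonal}) has squared norm $2 - 2 \operatorname{Re} \kappa(V)$. By naturality, diagonals are therefore characterised by $\kappa(V) = 1$, and approximate diagonals by $\kappa_n(V) \to 1$, for all simple $V$. We decompose $D = \bigoplus_n P_n \boxtimes Q_n$ with $P_n, Q_n$ simple, and write $\eta_n: 1 \to P_n \otimes Q_n$ for the components of $\eta$.

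\begin{lemma} \label{rigid}
If $\kappa(V) \neq 0$ then $V$ has a conjugate.
\end{lemma}

\proof Decompose $V \cdot D$ and $D \cdot V$ by splitting each $V \otimes P_n$ and each $Q_k \otimes V$ into simple objects. The matrix entries of $c_V$ with respect to these decompositions are elementary tensors. Since $\Bm$ preserves direct sums, some entry makes a nonzero contribution to $\kappa(V)$. That is, there are $f: V \otimes P_n \to P_k$ and $g: Q_n \to Q_k \otimes V$ with
$$
(\eta_k^* \otimes \id_V) \circ (f \otimes g) \circ (\id_V \otimes \eta_n) \neq 0.
$$
Put $W = P_n \otimes Q_k$ and
$$
r = (\id \otimes g) \circ \eta_n: 1 \to W \otimes V, \qquad s = \eta_k^* \circ (f \otimes \id): V \otimes W \to 1.
$$
Then the nonzero morphism above equals $(s \otimes \id_V) \circ (\id_V \otimes r)$. Passing to a suitable summand and rescaling, we may assume that $W$ is simple and that this composition is $\id_V$. The scalar $z = (\id_W \otimes s) \circ (r \otimes \id_W)$ then satisfies $(z \otimes \id_V) \circ r = r$, so $z = \id_W$. Hence $(r, s^*)$ solves the conjugate equations. \qed

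Assume now that $\BA$ is rigid. Call $i, j \in I$ connected if $\BA_{ij} \neq 0$. This is an equivalence relation, and we fix a set $I_0$ of representatives. Let $\Irr^0$ be the set of classes of simple objects in the components $\BA_{jk}$ with $k \in I_0$. By a \emph{weight} we mean a nonnegative function $\xi$ on classes of simple objects whose restriction $\xi_i$ to each $\Irr_i$ is a unit vector in $\ell^2(\Irr_i)$.

The central object in part b) of the next lemma is the one of Longo and Rehren \cite{LRehren}. For infinite categories, its unitary half-braiding and the relation with amenability were studied in \cite{NY}.

\begin{lemma} \label{overlap}
Let $\BA$ be rigid.
\begin{itemize}
\item[a)] For every prediagonal there is a weight $\xi$ such that $d(V) |\kappa(V)| \leq \bra \xi_i, \Gamma_V \xi_j \ket$ for all simple $V \in \BA_{ij}$.
\item[b)] For every weight $\xi$ supported on $\Irr^0$ there is a prediagonal such that $d(V) \kappa(V) = \bra \xi_i, \Gamma_V \xi_j \ket$ for all simple $V \in \BA_{ij}$.
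\end{itemize}
\end{lemma}

\proof $a)$ Put $\xi(P)^2 = \sum_{P_n \cong P} \|\eta_n\|^2$. This is a weight because $\eta$ is an isometry. If $\eta_n \neq 0$, then by Frobenius reciprocity we may take $Q_n = \bar{P}_n$, and $\eta_n$ is a multiple of $\bar{R}_{P_n}$.

For $S \in \Irr_i$ and $P \in \Irr_j$ let $z_{SP}$ denote the projection onto the $S \boxtimes \bar{P}$-isotypical part of an object of $\BA \boxtimes \BA$. These projections are natural, so they commute with $c_V$. The multiplicity of $S$ in $V \otimes P$ and the multiplicity of $\bar{P}$ in $\bar{S} \otimes V$ are both equal to $N_{VP}^S$. Taking partial traces we obtain
\begin{align*}
\|\Bm(z_{SP}) \circ (\id_V \otimes \eta)\|^2 &= \xi(P)^2 \, \frac{N_{VP}^S \, d(S)}{d(V) d(P)}, \\
\|\Bm(z_{SP}) \circ (\eta \otimes \id_V)\|^2 &= \xi(S)^2 \, \frac{N_{VP}^S \, d(P)}{d(V) d(S)}.
\end{align*}
Estimating each isotypical part separately gives
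$$
|\kappa(V)| \leq \frac{1}{d(V)} \sum_{S, P} N_{VP}^S \, \xi(S) \xi(P),
$$
as claimed.

$b)$ Let $D = \bigoplus_{P \in \Irr^0} P \boxtimes \bar{P}$. For $\alpha: S \to V \otimes P$ define $\alpha^\vee: \bar{P} \to \bar{S} \otimes V$ by
$$
\alpha^\vee = (\id \otimes \id \otimes \bar{R}_P^*) \circ (\id \otimes \alpha \otimes \id) \circ (R_S \otimes \id).
$$
Then $\Tr((\alpha^\vee)^* \beta^\vee) = \Tr(\alpha^* \beta)$. So if $\alpha$ runs through an orthonormal basis of isometries $S \to V \otimes P$, the morphisms $(d(P)/d(S))^{1/2} \alpha^\vee$ form an orthonormal basis of isometries $\bar{P} \to \bar{S} \otimes V$. Hence
$$
c_V = \sum_{S, P \in \Irr^0} \sum_\alpha \Big( \frac{d(P)}{d(S)} \Big)^{1/2} \alpha^* \boxtimes \alpha^\vee
$$
is a unitary $V \cdot D \to D \cdot V$ for every finite sum $V$ of simple objects. It does not depend on the choice of bases and is natural in $V$, so it extends to all objects. The identity $((\id \otimes \beta) \circ \alpha)^\vee = (\alpha^\vee \otimes \id) \circ \beta^\vee$ shows that $D$ is central.

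Let $\eta$ be the isometry with components $\xi(P) d(P)^{-1/2} \bar{R}_P$. By the conjugate equations,
$$
(\alpha^* \otimes \alpha^\vee) \circ (\id_V \otimes \bar{R}_P) = (\id_S \otimes \alpha^\vee (\alpha^\vee)^*) \circ (\bar{R}_S \otimes \id_V).
$$
For simple $V$, composing this with $\bar{R}_S^* \otimes \id_V$ gives the scalar $d(S)/d(V)$. Thus each triple $(S, P, \alpha)$ contributes $\xi(S) \xi(P)/d(V)$ to $\kappa(V)$. \qed

We can now prove the main result on diagonals.

\begin{theorem} \label{diagonals}
Let $\BA$ be a nuclear $C^*$-tensor category.
\begin{itemize}
\item[a)] $\BA$ has a diagonal if and only if it is of fusion type.
\item[b)] Assume $\End(1) = \mathbb{C}$. Then $\BA$ has an approximate diagonal if and only if $\BA \simeq \ind \C$ for an amenable rigid $C^*$-tensor category $\C$.
\end{itemize}
\end{theorem}

\proof If $\BA$ has a diagonal or an approximate diagonal, then it is rigid by Lemmas \ref{semisimple} and \ref{rigid}. We may therefore assume rigidity throughout. Assertion $b)$ is then immediate from Lemma \ref{overlap} and $\|\Gamma_V\| \leq d(V)$.

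Suppose that $\BA$ has a diagonal, and let $\xi$ be the weight from Lemma \ref{overlap} a). Fix $i \in I$. For simple $V \in \BA_{ii}$ we have $\bra \xi_i, \Gamma_V \xi_i \ket \geq d(V) \geq \|\Gamma_V\|$, and hence $\Gamma_V \xi_i = d(V) \xi_i$. The function $h = \xi/d$ on $\Irr_i$ therefore satisfies
$$
h(S) = \sum_P \frac{N_{VP}^S \, d(P)}{d(V) d(S)} \, h(P).
$$
By (\ref{dimensions}) the right hand side is a convex combination. Since $h$ is square summable, it attains a positive maximum at some $S$, say $S \in \BA_{ik}$. For any simple $P \in \BA_{ik}$ choose a simple summand $V$ of $S \otimes \bar{P}$. Then $N_{VP}^S > 0$, and so $h(P) = h(S)$. It follows that $\BA_{ik}$ has only finitely many simple objects.

If $\BA_{ij} \neq 0$, fix a simple object $T \in \BA_{kj}$. Every simple object of $\BA_{ij}$ is a summand of $P \otimes T$ for some simple $P \in \BA_{ik}$. Hence $\BA$ is of fusion type.

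Conversely, let $\BA$ be of fusion type, and let $d_i$ be the restriction of $d$ to the finite nonempty set $\Irr_i \cap \Irr^0$. By (\ref{dimensions}) we have $\Gamma_V d_j = d(V) d_i$ for simple $V \in \BA_{ij}$. This gives $\|d_i\| \leq \|d_j\|$, and equality holds by symmetry. For the weight $\xi_i = d_i/\|d_i\|$, Lemma \ref{overlap} b) yields $\kappa(V) = 1$ for all simple $V$. \qed

\subsection{$2$-dualisability}

We use module categories and balanced tensor products as defined in \cite[section 5]{AV}. Let $\BR$ be a $C^*$-tensor category and $\BM$ a left $\BR$-module category. Suppose that we are given a right module category $\BN$, an $\BR$-bimodule functor $\ev: \BM \boxtimes \BN \to \BR$, and a balanced tensor product $\BN \boxtimes_\BR \BM$.

For $M' \in \BM$, the balanced functor $(N, M) \mapsto \ev(M' \boxtimes N) \otimes M$ extends to $\BN \boxtimes_\BR \BM$. We denote its value at an object $C$ by $\bra M', C \ket$. By the universal property, the action of morphisms in the variable $M'$ and the module constraints extend as well, naturally in $C$. Thus every $C$ defines a module functor $\bra -, C \ket: \BM \to \BM$, and morphisms $C \to C'$ define module transformations. In the same way $C$ defines a module functor $\BN \to \BN$.

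The module category $\BM$ is \emph{dualisable} if these data and $C$ can be chosen such that both module functors are isomorphic to the identity. The following are the usual conditions for $2$-dualisability in a Morita category, compare \cite{Lurie}, \cite{DSPS}, \cite{BJS}. We write $\BA^{\mathrm{rev}}$ for $\BA$ with the reversed tensor product.

\begin{definition}
A $C^*$-tensor category $\BA$ is $2$-dualisable if it is dualisable both as a $C^*$-category and as a left module category over $\BA \boxtimes \BA^{\mathrm{rev}}$.
\end{definition}

\begin{theorem} \label{twodualisable}
Every $2$-dualisable $C^*$-tensor category is of fusion type. In particular, it is Morita equivalent to a countable direct sum of ind-categories of unitary fusion categories.
\end{theorem}

\proof By Theorem \ref{dualisable} such a category $\BA$ is semisimple, hence nuclear. Let $\BR = \BA \boxtimes \BA^{\mathrm{rev}}$ and $\BM = \BA$, and choose $\BN, \ev$ and $C$ as above.

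The summands of objects $N \boxtimes_\BR M$ form a countably additive subcategory of $\BN \boxtimes_\BR \BM$ through which the universal balanced functor factorises. By the universal property, every object lies in this subcategory. Hence $C \leq N \boxtimes_\BR M$ for some $N$ and $M$, and we obtain an isometric bimodule transformation
$$
\tau: \id \cong \bra -, C \ket \to \ev(- \boxtimes N) \otimes M = \Bm \circ G.
$$
Here $G: \BA \to \BA \boxtimes \BA$ is the bimodule functor obtained by composing $\ev(- \boxtimes N)$ with $P \boxtimes Q \mapsto (P \otimes M) \boxtimes Q$. The unitaries $V \cdot G(1) \cong G(V) \cong G(1) \cdot V$ make $D = G(1)$ a central object. Since $\tau$ is compatible with both module structures, $\eta = \tau_1$ satisfies (\ref{diagonal}). So $\BA$ is of fusion type by Theorem \ref{diagonals}.

Finally, let $e = \bigoplus_{k \in I_0} 1_k$. Each $1_j$ is a summand of $P \otimes \bar{P}$ for some $P \in \Irr^0$. Hence the corner $e \BA e = \bigoplus_{k \in I_0} \BA_{kk}$ is full, and each $\BA_{kk}$ is the ind-category of a unitary fusion category. \qed

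For example, neither the category of Hilbert spaces graded by an infinite countable group nor the category of unitary representations of $SU_q(2)$ is $2$-dualisable, although their algebraic counterparts are \cite{BJS}.

\section{The Brauer group} \label{secbrauer}

In this section $X$ is again arbitrary, and we compute the group $\Br_2(X)$.

\subsection{Azumaya categories}

We begin by describing the structure which is forced by invertibility.

\begin{definition}
A matrix category is a nonzero semisimple $C^*$-tensor category in which every component $\BA_{ij}$ has a unique simple object $E_{ij}$ up to isomorphism, and $E_{ij} \otimes E_{jk} \cong E_{ik}$. A $C^*$-tensor category over $X$ is Azumaya if it is \'etale and all its fibres are matrix categories.
\end{definition}

The next lemma is a categorical form of the fact that a surjective pairing in a Morita context is bijective.

\begin{lemma} \label{matrix}
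Let $\BL$ be a semisimple $C^*$-tensor category and $1_0$ a simple summand of its unit. If the corner $\BL_{00}$ is full and has $1_0$ as its only simple object, then $\BL$ is a matrix category.
\end{lemma}

\proof Fix $i$. By fullness there are simple objects $M \in \BL_{i0}$ and $N \in \BL_{0i}$ and a projection $q \in \End(M \otimes N)$ with range isomorphic to $1_i$. The object $N \otimes M$ is a multiple of $1_0$, say with multiplicity space $H$.

Since $M$ and $N$ are simple, the maps $t \mapsto \id_M \otimes t$ and $t \mapsto t \otimes \id_N$ are isomorphisms from $\End(N \otimes M) = \LH(H)$ onto $\End(M \otimes N \otimes M)$ and $\End(N \otimes M \otimes N)$, respectively. So we can write $q \otimes \id_M = \id_M \otimes q'$ and $\id_N \otimes q = q'' \otimes \id_N$. Then
$$
q \otimes q = \id_M \otimes q' q'' \otimes \id_N.
$$
It follows that $q' q''$ is a projection on $H$, and that the range of $q \otimes q$ is a multiple of $M \otimes N$. This range is also isomorphic to $1_i \otimes 1_i \cong 1_i$. Hence $M \otimes N \cong 1_i$. From $M \otimes N \otimes M \cong M$ we then get $\dim H = 1$, that is, $N \otimes M \cong 1_0$.

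Denote these objects by $M_i$ and $N_i$. The functor $M_i \otimes - \otimes N_j$ is an equivalence $\BL_{00} \to \BL_{ij}$, and the objects $E_{ij} = M_i \otimes N_j$ have the required properties. \qed

\begin{prop} \label{azumaya}
Let $\BA, \BB$ be $C^*$-tensor categories over $X$.
\begin{itemize}
\item[a)] If $\BA$ and $\BB$ are Morita equivalent, then $\BA$ is Azumaya iff $\BB$ is.
\item[b)] $\BA \boxtimes_X \BB$ is Azumaya iff both $\BA$ and $\BB$ are.
\item[c)] If $\BA$ is Azumaya, a corner $e \BA e$ is full iff $e_x \neq 0$ for all $x \in X$.
\end{itemize}
In particular, every invertible $C^*$-tensor category over $X$ is Azumaya.
\end{prop}

\proof We start with $c)$, where necessity is clear. Let $\BA = \Hilb_A$. If all $e_x$ are nonzero, then every fibre of $W = \HH_A \otimes e \otimes \HH_A$ contains all simple objects. So $W$ is a full Hilbert module, and $1 \leq W^\infty \cong W$.

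$a)$ We may assume that $\BB = e \BA e$ is a full corner. If $\BA$ is Azumaya, then $\BB$ is \'etale and its fibres are nonzero corners of matrix categories. Hence $\BB$ is Azumaya.

Conversely let $\BB$ be Azumaya, and choose $M \cong M \otimes e$ and $N \cong e \otimes N$ with $1 \leq M \otimes N$. The identity functor of $\BA$ is a summand of
$$
V \mapsto M \otimes (N \otimes V \otimes M) \otimes N,
$$
and $N \otimes V \otimes M$ lies in $\BB$. So $\BA$ is a retract of $\BB$, and it is \'etale by Theorem \ref{dualisable}. For $x \in X$ choose a simple summand $1_0$ of $e_x$. Since $e_x \cong \bigoplus_j E_{j0} \otimes E_{0j}$, the corner of $\BA_x$ defined by $1_0$ is full. By Lemma \ref{matrix}, $\BA_x$ is a matrix category.

$b)$ A product of retracts of $\Hilb_X$ is a retract of $\Hilb_X$, and a product of matrix categories is a matrix category. This gives one implication.

Assume that $\BA \boxtimes_X \BB$ is Azumaya, and choose $F: \BA \boxtimes_X \BB \to \Hilb_X$ and $G$ with $\id \leq G \circ F$. All fibres of $F(1 \boxtimes 1)$ are nonzero, so this module is full and $C_0(X) \leq F(1 \boxtimes 1^\infty)$. Writing $F' = F(1 \boxtimes -): \BB \to \Hilb_X$ we get
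$$
\id_\BA \leq (\id \boxtimes F') \circ (- \boxtimes 1^\infty).
$$
Thus $\BA$ is a retract of $\BA \boxtimes_X \BB$, and it is \'etale by Theorem \ref{dualisable}. The same holds for $\BB$.

The components of $\BA_x \boxtimes \BB_x$ are the categories $(\BA_x)_{ij} \boxtimes (\BB_x)_{kl}$. Each of them has exactly one simple object, so the same is true for both factors. Since $(E_{ij} \otimes E_{jm}) \boxtimes 1_k$ is simple, so is $E_{ij} \otimes E_{jm}$. Hence $\BA_x$ is a matrix category, and likewise $\BB_x$.

The last claim follows from $a)$ and $b)$, because $\Hilb_X$ is Azumaya. \qed

\subsection{The Dixmier-Douady class}

Let $\BA = \Hilb_A$ be Azumaya, and let $Y = \hat{A}$. By a \emph{line} over an open set $U \subset X$ we mean an object of $\BA|_U$ whose fibres over $U$ are all simple. A \emph{local unit} over $U$ is a direct summand of $1|_U$ which is a line.

The support $Z \subset Y$ of the unit object is open and maps onto $X$. If $\sigma: U \to Z$ is a continuous section, then $\sigma(U)$ is open and closed in $p^{-1}(U)$, and its characteristic function cuts out a local unit. So local units exist near every point.

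\begin{lemma} \label{lines}
Let $e, f$ be local units over $U$. Near every point of $U$ there is a line in $e \BA|_U f$, and any two such lines are locally unitarily isomorphic. If $g \in e \BA|_U f$ is a line over $U$, then $\End(g) = C_b(U)$, and $V \mapsto V \otimes_{C_0(U)} g$ is an equivalence $\Hilb_U \to e \BA|_U f$.
\end{lemma}

\proof The category $e \BA|_U f = \Hilb_B$ is \'etale with one simple object in each fibre. So $B$ is a continuous trace algebra with spectrum $U$. If $a \in B$ is a rank one projection near $x$, then $\overline{aB}$ is a line near $x$.

A line $g$ over $U$ is a full Hilbert $B$-module, and all irreducible representations of $\KH(g)$ are one-dimensional. Hence $\KH(g) = C_0(U)$ and $g$ is an imprimitivity bimodule, which gives the last two claims.

If $g'$ is another line, choose $t \in \KH(g, g')$ with $t_x \neq 0$. Near $x$ the function $t^* t$ is invertible and $t (t^* t)^{-1/2}$ is unitary. \qed

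For an open cover $(U_i)$ we write $U_{ij} = U_i \cap U_j$, and so on.

\begin{definition}
A system of matrix units for $\BA$ consists of a countable open cover $(U_i)_{i \in I}$ of $X$, local units $e_i$ over $U_i$, lines $g_{ij} \in e_i \BA|_{U_{ij}} e_j$ over $U_{ij}$, and unitaries $\mu_{ijk}: g_{ij} \otimes g_{jk} \to g_{ik}$ over $U_{ijk}$.
\end{definition}

The object $g_{ij} \otimes g_{jk}$ is a line over $U_{ijk}$. So Lemma \ref{lines} and two applications of Lemma \ref{refinement} show that systems of matrix units exist. They can be restricted to refinements of the cover.

Given such a system, we define continuous functions $\omega_{ijkl}: U_{ijkl} \to \mathbb{T}$ by
\begin{equation} \label{cocycle}
\mu_{ijl} \circ (\id \otimes \mu_{jkl}) \circ \alpha = \omega_{ijkl} \; \mu_{ikl} \circ (\mu_{ijk} \otimes \id),
\end{equation}
where $\alpha$ is the associator. Comparing the five ways of multiplying $g_{ij}, g_{jk}, g_{kl}, g_{lm}$ and using the pentagon axiom gives
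\begin{equation} \label{cocycleidentity}
\omega_{ijkl} \, \omega_{ijlm} \, \omega_{jklm} = \omega_{iklm} \, \omega_{ijkm}.
\end{equation}
Thus $\omega$ is a $3$-cocycle with values in the sheaf $\underline{\mathbb{T}}$ of continuous circle-valued functions. We define
$$
\delta(\BA) = [\omega] \in H^3(X, \underline{\mathbb{T}}) \cong H^4(X, \mathbb{Z}),
$$
where the isomorphism comes from the exponential sequence.

\begin{prop} \label{invariant}
The class $\delta(\BA)$ does not depend on the system of matrix units. It is invariant under Morita equivalence, and $\delta(\BA \boxtimes_X \BB) = \delta(\BA) + \delta(\BB)$ for Azumaya categories $\BA$ and $\BB$.
\end{prop}

\proof Let $(e_i, g_{ij}, \mu_{ijk})$ and $(e'_i, g'_{ij}, \mu'_{ijk})$ be two systems. By Lemmas \ref{lines} and \ref{refinement} we may assume that they live on the same cover, and that there are lines $h_i \in e_i \BA|_{U_i} e'_i$ over $U_i$ and unitaries $\nu_{ij}: g_{ij} \otimes h_j \to h_i \otimes g'_{ij}$ over $U_{ij}$. Define $b_{ijk}: U_{ijk} \to \mathbb{T}$ by
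$$
\nu_{ik} \circ (\mu_{ijk} \otimes \id) = b_{ijk} \; (\id \otimes \mu'_{ijk}) \circ (\nu_{ij} \otimes \id) \circ (\id \otimes \nu_{jk}).
$$
Tensor (\ref{cocycle}) on the right with $h_l$, compose with $\nu_{il}$, and apply this relation twice on each side. The result is
$$
b_{ijl} \, b_{jkl} \, \omega'_{ijkl} = \omega_{ijkl} \, b_{ikl} \, b_{ijk}.
$$
Hence $\omega$ and $\omega'$ differ by the coboundary of $b$.

Tensor equivalences carry systems of matrix units to systems of matrix units with the same cocycle. A system for a full corner of $\BA$ is also a system for $\BA$. Together with Proposition \ref{azumaya} a) this gives Morita invariance. Finally, the exterior product of systems for $\BA$ and $\BB$ on a common cover is a system for $\BA \boxtimes_X \BB$, and its cocycle is the product of the two cocycles. \qed

\subsection{Classification}

Let $\omega$ be a $3$-cocycle on a countable open cover $(U_i)_{i \in I}$. We define a $C^*$-tensor category $\BK(\omega)$ over $X$ whose underlying category consists of the Hilbert modules over $\bigoplus_{i,j} C_0(U_{ij})$. Its objects are matrices $V = (V_{ij})$ with $V_{ij} \in \Hilb_{U_{ij}}$, and the tensor product is
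$$
(V \otimes W)_{ik} = \bigoplus_j V_{ij} \otimes_{C_0(X)} W_{jk}.
$$
Here the $j$-th summand is a Hilbert module over the ideal $C_0(U_{ijk})$ of $C_0(U_{ik})$. The unit is the diagonal matrix with entries $C_0(U_i)$.

The associator multiplies the summand indexed by $i, j, k, l$ by $\omega_{ijkl}$. The left and right unitors multiply $V_{ij}$ by $\omega_{iiij}^{-1}$ and $\omega_{ijjj}$, respectively. The pentagon axiom is (\ref{cocycleidentity}). The unit axioms follow from its special cases $\omega_{ijjk} = \omega_{ijjj} \, \omega_{jjjk}$ and $\omega_{iiii} = 1$.

The category $\BK(\omega)$ is Azumaya. Let $g_{ij}$ be the module $C_0(U_{ij})$ placed in position $(i,j)$, let $e_i = g_{ii}$, and let $\mu_{ijk}$ be multiplication of functions. This system of matrix units shows that $\delta(\BK(\omega)) = [\omega]$.

\begin{prop} \label{linking}
If an Azumaya category $\BA$ has a system of matrix units with cocycle $\omega$, then $\BA$ is Morita equivalent to $\BK(\omega)$.
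\end{prop}

\proof Adjoin an index $*$ to $I$, with $U_* = X$ and $e_* = 1$. Let $\BL$ be the category of matrices $(V_{ab})$ indexed by $I \cup \{*\}$ with entries $V_{ab} \in e_a \BA|_{U_{ab}} e_b$. Matrix multiplication, together with the associators and unitors of $\BA$, makes $\BL$ a $C^*$-tensor category over $X$. Its unit is the diagonal matrix with entries $e_a$.

The $C^*$-algebra underlying $\BL$ is a direct sum of ideals of $A$, so $\BL$ is \'etale. Every component of $\BL_x$ is a component of $\BA_x$, with the same multiplication. Hence $\BL$ is Azumaya. By Proposition \ref{azumaya} c), both the corner $\BA$ corresponding to $*$ and the corner $\BL'$ corresponding to $I$ are full.

By Lemma \ref{lines}, the formula $F(V)_{ij} = V_{ij} \otimes_{C_0(U_{ij})} g_{ij}$ defines an equivalence $F: \BK(\omega) \to \BL'$ over $X$. The unitaries $\mu_{ijk}$ give a natural unitary $F(V) \otimes F(W) \to F(V \otimes W)$. Its compatibility with the associators is precisely equation (\ref{cocycle}). So $F$ is a tensor equivalence. \qed

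We arrive at the main result of this section.

\begin{theorem} \label{brauer}
For a $C^*$-tensor category $\BA$ over $X$ the following are equivalent.
\begin{itemize}
\item[a)] $\BA$ is invertible.
\item[b)] Every point of $X$ has an open neighbourhood $U$ such that $\BA|_U$ is Morita equivalent to $\Hilb_U$.
\item[c)] $\BA$ is Azumaya.
\end{itemize}
Moreover, $\delta$ induces an isomorphism of groups
$$
\Br_2(X) \cong H^4(X, \mathbb{Z}).
$$
\end{theorem}

\proof Let $\BA, \BB$ be Azumaya with $\delta(\BA) = \delta(\BB)$. Then there are systems of matrix units on a common cover whose cocycles differ by a coboundary. Multiplying the unitaries $\mu_{ijk}$ by functions $b_{ijk}$ changes the cocycle by the coboundary of $b$, so we may assume that the two cocycles agree. By Proposition \ref{linking}, $\BA$ and $\BB$ are Morita equivalent.

Every class in $H^3(X, \underline{\mathbb{T}})$ is represented on a countable cover, and hence is of the form $\delta(\BK(\omega))$. Together with Proposition \ref{invariant}, this shows that $\delta$ is an isomorphism from the monoid of Morita classes of Azumaya categories onto the group $H^4(X, \mathbb{Z})$. In particular $c)$ implies $a)$. The converse is part of Proposition \ref{azumaya}, so this monoid is $\Br_2(X)$.

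If $\BA$ is Azumaya and $e$ is a local unit over $U$, then $e$ alone provides a system of matrix units for $\BA|_U$ with trivial cocycle. So $c)$ implies $b)$. Conversely, $b)$ implies by Proposition \ref{azumaya} a) that $\BA$ is Azumaya over the members of an open cover of $X$. Since $X$ is Hausdorff, the spectrum of the underlying algebra is then Hausdorff. The remaining conditions are local, so $\BA$ is Azumaya. \qed

By a theorem of Serre, every torsion class in the third cohomology of a finite complex is represented by a unital continuous trace algebra \cite{Grothendieck}. We close by showing that this has no analogue for tensor categories. Recall from \cite{AV} that an object $V$ is \emph{finitely presentable} if $\KH(V)$ is unital.

\begin{prop}
Let $X$ be compact, locally path connected and simply connected. If an invertible $C^*$-tensor category $\BA$ over $X$ has a nonzero finitely presentable object, then $\delta(\BA) = 0$.
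\end{prop}

\proof The support of such an object is a nonempty compact open subset of $Y$, hence a finite covering space of $X$. So there is a continuous section $\sigma: X \to Y$.

Define $r: Y \to Z$ by sending the point corresponding to $E_{ij}$ to the point corresponding to $1_i$ in the same fibre. Given $y \in Y$, let $\sigma': U \to Z$ be a local section through $r(y)$, with local unit $e$. The spectrum of $e \BA|_U$ is an open neighbourhood of $y$ on which $r = \sigma' \circ p$. Hence $r$ is continuous.

The section $r \circ \sigma$ defines a local unit over all of $X$, and therefore a system of matrix units with trivial cocycle. \qed

\appendix

\section{Refinements of open covers}

The following fact is standard in \v{C}ech theory. We include the short proof.

\begin{lemma} \label{refinement}
Let $(U_i)$ be an open cover of $X$, let $n \geq 0$, and suppose that an open cover of each $U_{i_0 \dots i_n}$ is given. Then there is a countable open cover $(V_a)$ of $X$ with $V_a \subset U_{\tau(a)}$ such that every nonempty $V_{a_0 \dots a_n}$ lies in a member of the given cover of $U_{\tau(a_0) \dots \tau(a_n)}$.
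\end{lemma}

\proof We may assume that $(U_i)$ is locally finite. Choose an open cover $(W_i)$ with $\overline{W}_i \subset U_i$. For $x \in X$ choose $\tau(x)$ with $x \in W_{\tau(x)}$. By local finiteness there is an open neighbourhood $V_x \subset W_{\tau(x)}$ of $x$ with two properties. Firstly, $V_x$ meets $W_i$ only if $x \in U_i$. Secondly, whenever $x \in U_{i_0 \dots i_n}$, the set $V_x$ lies in a member of the given cover of $U_{i_0 \dots i_n}$.

If $V_{x_0} \cap \dots \cap V_{x_n}$ is nonempty, the first property gives $x_0 \in U_{\tau(x_0) \dots \tau(x_n)}$, and the second property applies to $V_{x_0}$. It remains to pass to a countable subcover. \qed

\end{document}
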